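\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=.9in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\Ent}{\mathsf H}
\DeclareMathOperator{\pma}{pm}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\In}{In}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\title{One-factorisations of complete and random regular graphs:\\ counting, sampling and nesting}
\author{Claude}
\date{Autonomous unpublished manuscript}

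\begin{document}
\maketitle
\vspace{-3em}
\begin{abstract}
A one-factorisation of a $d$-regular graph is a partition of its edges into $d$ perfect matchings. We prove that, for even $n$, the number of one-factorisations of $K_n$ is
\[
(1+o(1))\,e^{-1/6}\bigl(\sqrt2\,e^{1/4}\bigr)^{n-2}\,
\frac{((n-1)!)^{n-1}}{(n-1)^{\binom n2}} .
\]
Earlier bounds determined it up to a factor $e^{o(n^2)}$. We give a polynomial-time algorithm that samples a nearly uniform one-factorisation of $K_n$, or of a random $d$-regular graph whenever $d$ and $n-d$ tend to infinity. In the same range, the union of $d$ matchings of a random one-factorisation of $K_n$ is asymptotically a uniform $d$-regular graph. This proves the nesting conjecture of Gao, Isaev and McKay for even $n$ in that range.

We adapt the weighted sequential construction that Galanis and Zhang used for vertex colourings. Matchings are removed one at a time, and an exact weight corrects the bias. A local repair, whose endpoint distribution is essentially independent of the current matching, expands each factor of the weight in centred subgraph counts. We control these counts in a planted model in which the matchings are exchangeable.
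\end{abstract}

\section{Introduction}

A basic question about a combinatorial design is whether one can count its instances accurately and generate one at random. One-factorisations of the complete graph $K_n$, with $n$ even, are a classical example. They are the schedules of a round-robin tournament, and they are easy to construct. Their enumeration was studied by Cameron~\cite{Cam}. The upper bound of Linial and Luria~\cite{LL} and the lower bounds of Keevash~\cite{Kee} and of Ferber, Jain and Sudakov~\cite{FJS} show that there are $((1+o(1))n/e^2)^{n^2/2}$ of them. This leaves a factor $e^{o(n^2)}$ undetermined, and to our knowledge no polynomial-time nearly uniform sampler was known.

The natural procedure is to remove uniformly random perfect matchings until no edges remain. The probability of an outcome is the reciprocal of a product of $n-1$ numbers of perfect matchings. To bound the product, one needs the factor at degree $k$ to a relative accuracy of about $1/k$. The standard bounds for perfect matchings are far coarser. Moreover, the last graphs of the process are sparse and depend on all earlier choices.

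Our main contribution is to control this product at all degrees. Throughout, $n$ is even and tends to infinity, and $G(n,d)$ is a uniformly random $d$-regular graph on $[n]$.

\begin{theorem}\label{th:count}
The number of one-factorisations of the labelled graph $K_n$, with the matchings unordered, is
\[
(1+o(1))\,e^{-1/6}\bigl(\sqrt2\,e^{1/4}\bigr)^{n-2}\,
\frac{((n-1)!)^{n-1}}{(n-1)^{\binom n2}} .
\]
\end{theorem}

\begin{theorem}\label{th:sample}
There is a randomised algorithm with running time $n^{O(1)}$ such that the following holds. If $G=K_n$, its output is within total variation distance $o(1)$ of a uniform one-factorisation of $G$. If $\min\{d,n-d\}\to\infty$, the same is true with high probability over $G\sim G(n,d)$.
\end{theorem}

Gao, Isaev and McKay~\cite{GIM} conjectured that, for $d_1\le d_2$, the graphs $G(n,d_1)$ and $G(n,d_2)$ can be coupled so that the first lies inside the second with high probability. They exclude only the pairs $(1,2)$ and $(n-3,n-2)$. A single random one-factorisation supplies such a coupling.

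\begin{theorem}\label{th:nest}
Let $M_1,\dots,M_{n-1}$ be a uniformly random ordered one-factorisation of $K_n$. If $\min\{d,n-d\}\to\infty$, then $M_1\cup\dots\cup M_d$ is within total variation distance $o(1)$ of $G(n,d)$. Consequently, if $d_1\le d_2$, $d_1\to\infty$ and $n-d_2\to\infty$, there is a coupling with $\Prb(G(n,d_1)\subseteq G(n,d_2))=1-o(1)$.
\end{theorem}

The three theorems are proved in Section~\ref{sec:main}.

\begin{remark}
The exact counts for $n=12$ and $n=14$ are about $2.5228\cdot10^{17}$ and $9.8759\cdot10^{28}$~\cite{KO}. Their ratios to the formula in Theorem~\ref{th:count} are about $1.006$ and $1.003$.
\end{remark}

\subsection{Further related work and our approach}

\paragraph{Enumeration.}
McLeod~\cite{McL} counted sequences of $k$ disjoint perfect matchings of $K_n$ for $k=o(n^{5/6})$. Hasheminezhad and McKay~\cite{HM} proposed a formula for partitions of $K_n$ into regular factors and proved it in several ranges. After ordering the matchings, our formula is their expression for $n-1$ factors of degree one, multiplied by $e^{-1/6}$. Counting by successive extension is also the approach to Latin rectangles of Godsil and McKay~\cite{GM} and, recently, Li~\cite{Li}.

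\paragraph{Nesting of random regular graphs.}
For fixed $d\ge3$, a union of $d$ disjoint random perfect matchings is contiguous to $G(n,d)$~\cite{Jan,MRRW}. Gao~\cite{Gao} and Hollom, Lichev, Mond, Portier and Wang~\cite{HLMPW} proved cases of the nesting conjecture with $d_1$ up to about $n^{1/7}$, and Gao treated consecutive degrees up to $o(n^{1/3})$. The latter paper also compares unions of matchings with $G(n,d)$ in total variation for $d$ up to a small power of $n$. The sandwich theorem of Behague, Il'kovi\v c and Montgomery~\cite{BIM} covers $d_1\gg\log n$ with $d_2\ge(1+\varepsilon)d_1$, and dense cases appear in~\cite{GIM,IMSZ}. To our knowledge, cases such as $d_1\approx\sqrt n$ and $d_2=d_1+1$ were open.

\paragraph{Weighted sequential samplers.}
Our starting point is the colouring sampler of Galanis and Zhang~\cite{GZ}. They insert constraints one at a time and attach an exact score to each step. Their helper pair makes the mean score independent of the neighbourhood used for the local repair. They then bound the accumulated score by a martingale argument and a transfer to a planted model, and finish with a rejection step.

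We follow this scheme with a whole perfect matching as one step. We do not use the helper pair itself. Two other cancellations take its place: our repair ends at an almost uniform vertex whatever the current matching is, and in our planted model each removed matching has an exactly known mean. The final selection step is importance resampling, in the spirit of~\cite{CD}. Alternating paths were used to count matchings in expanders in~\cite{ENO}, and moments of Gaussian permanents like those in Section~\ref{sec:second} are studied in~\cite{Nez}.

\subsection{Notations}

Put $N=n-1$, so that $K_n$ has $N!!$ perfect matchings. Let $\cG_k$ be the set of $k$-regular graphs on $[n]$. For $G\in\cG_k$, write $G^c$ for its complement, $\pma(G)$ for its number of perfect matchings, and $F(G)$ for its number of \emph{ordered} one-factorisations. A \emph{$k$-sequence} is a sequence $M_1,\dots,M_k$ of disjoint perfect matchings of $K_n$, and $U_j=M_1\cup\dots\cup M_j$. Let $L_k$ be the number of $k$-sequences and $\mu_k$ the uniform distribution on them. We write $\Ent$ for Shannon entropy and ``whp'' for ``with probability $1-o(1)$''.

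We identify graphs with their adjacency matrices. Let $J$ be the all-ones matrix, and let $\|\cdot\|$ and $\|\cdot\|_F$ be the operator and Frobenius norms. For $G\in\cG_k$ and a fixed graph $H$ with $c(H)$ components, set
\[
B_G=\frac Gk-\frac{J-I}N,\qquad
I_H(G)=\sum_{\phi}\ \prod_{e\in E(H)}B_G(\phi(e)),
\]
where $\phi$ ranges over the injections $V(H)\to[n]$. The matrix $B_G$ has zero diagonal and zero row sums, and
\begin{equation}\label{eq:compl}
(N-k)B_{G^c}=-kB_G .
\end{equation}
The \emph{removal process} from $G$ repeatedly deletes a uniformly random perfect matching of the current graph, and stops if there is none.

\subsection{Key proof ideas}

\paragraph{Local repairs.}
In a graph with a polynomial spectral gap, we move an unmatched vertex along a short random alternating path. The move is reversible, and its endpoint is almost uniform for every matching. The only significant corrections come from paths that meet themselves. Iterating shows that $\log\pma(G)$ is an explicit number $a_k$ plus a combination of the counts $I_H(G)$, where $H$ has minimum degree at least two.

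\paragraph{The planted model.}
Weighting the removal process by its product of scores gives a uniform one-factorisation. There the matchings are exchangeable, so $U_k$ is a random sample of $k$ of them. In the expectation of $I_H(U_k)$, terms in which a matching is used only once vanish. The remaining terms are $O(k^{-2})$, which is summable.

\paragraph{The last few matchings.}
Below degree $n^{1/100}$ we use a second moment bound for $F$. This requires that few matchings of the planted model resemble a uniform sequence. Symmetry under relabelling shows that any entropy deficit in a small block is repeated in many other blocks, and this forces the deficit to be small.

\paragraph{The lower bound.}
The steps above bound $F(K_n)$ from above. For the lower bound we analyse the removal process directly while it is dense. The same upper bound then shows that the graph it leaves is nearly uniform. From this we deduce that most regular graphs of a suitable degree, and their complements, have the predicted number of one-factorisations.

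\section{The algorithm and proofs of the main theorems}\label{sec:main}

\subsection{Parameters and standard estimates}

Set $K=\lceil n^{1/100}\rceil$, $K_1=K^{10}$, and
\[
\theta=\tfrac12\log2+\tfrac14-\tfrac1{6n},\qquad
f(k)=(k-1)\theta+n\log k!-\tfrac{nk}2\log k,\qquad a_k=f(k)-f(k-1).
\]
Theorem~\ref{th:count} states that $F(K_n)=e^{f(N)+o(1)}$. Let $g(x)=1+(1/x-1)\log(1-x)=x/2+x^2/6+\cdots$. By Stirling's formula, for $k\ge2$,
\begin{equation}\label{eq:ak}
a_k=\log N!!+\frac n2\log\frac kN+\frac n2\,g(1/k)-\frac14-\frac1{3N}+O(n^{-2}).
\end{equation}

\begin{theorem}[Known results]\label{th:known}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item {\rm\cite{MW90,MW91,LW}} Uniformly for $1\le k<N$, with $p=k/N$,
\[
|\cG_k|=(1+o(1))\sqrt2\,e^{1/4}\bigl(p^p(1-p)^{1-p}\bigr)^{\binom n2}\binom Nk^{n}
=e^{f(N)-f(k)-f(N-k)+o(1)}.
\]
For $k\le K$, also $|\cG_k|=\sqrt2\,(nk/e)^{nk/2}(k!)^{-n}\exp(-\frac{k^2-1}4+O(k^3/n))$.
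\item {\rm\cite{BM,Gao}} For $3\le k\le K$, the variable $X=\pma(G(n,k))$ satisfies $\log\E X=a_k+O(k^3/n)$ and $\Var X=O(k^{-3}+n^{-1/3})(\E X)^2$.
\item {\rm\cite{BFSU,McK}} For $3\le k\le K$, whp all nontrivial eigenvalues of $G(n,k)$ are $O(\sqrt k)$. For fixed $t$, any $t$ given pairs are all edges with probability $O((k/n)^t)$.
\end{enumerate}
\end{theorem}

We also use a standard type of switching estimate, proved in Appendix~\ref{sec:packing}.

\begin{lemma}\label{lem:pack}
Let $G_1,G_2$ be graphs on the same $s$ vertices, with maximum degrees at most $\Delta\le s^{1/5}$. A uniformly random relabelling of $G_1$ is edge-disjoint from $G_2$ with probability
\[
\exp\bigl(-2|E(G_1)||E(G_2)|/s^2+O(\Delta^4/s)\bigr).
\]
\end{lemma}

In particular, for $j\le K_1$ every $G\in\cG_j$ has $\pma(G^c)=N!!\,e^{-j/2+O(j^4/n)}$. Together with~\eqref{eq:ak} and Theorem~\ref{th:known}(i), this gives, for $j\le K_1$,
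\begin{equation}\label{eq:L}
L_j=(N!!)^je^{-j(j-1)/4+O(j^5/n)}=e^{f(N)-f(N-j)+o(1)},\qquad
L_j/|\cG_j|=e^{f(j)+o(1)}.
\end{equation}
It also shows that, for $j\le K$, the first $j$ matchings under $\mu_K$ have density $1+o(1)$ with respect to $\mu_j$.

\subsection{The four key estimates}

The following lemmas are proved in Sections~\ref{sec:repair}--\ref{sec:second}, in order.

\begin{lemma}[Expansion of one score]\label{lem:expand}
There are a finite family $\cH$ of nonempty simple graphs of minimum degree at least two, and polynomials $p_H(x,y)$ for $H\in\cH$, such that the following holds for every $G\in\cG_k$ with $\|B_G\|\le n^{-1/1000}$.
\begin{enumerate}[label=(\roman*)]
\item $\pma(G)>0$. For fixed $t$ and every set $S$ of $2t$ vertices, $\pma(G-S)=(1+O(1/k))k^{-t}\pma(G)$.
\item If $k\ge K$, then
$\displaystyle\log\pma(G)=a_k+\sum_{H\in\cH}p_H(1/k,1/N)\,N^{1-c(H)}I_H(G)+O(k^{-2})$.
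\end{enumerate}
\end{lemma}

Fix an integer $b\ge3$ bounding the number of edges of every $H\in\cH$. Put $\eta=1/(100b)$ and $m=\lceil n^{1-\eta}\rceil$, so that $(n/m)^b\le n^{0.01}$. Call $G\in\cG_k$ \emph{flat} if $\|B_G\|\le(\log n)/\sqrt k$. Call it \emph{tame} if it is flat and $|I_H(G)|\le n^{-1.2}$ for all $H\in\cH$.

\begin{lemma}[The dense phase]\label{lem:dense}
Whp the removal process from $K_n$ reaches degree $m$, and all its graphs of degrees $N,N-1,\dots,m$ are tame.
\end{lemma}

We use two \emph{planted laws} on $r$-sequences. The \emph{full} law is $\mu_N$, with $r=N$. The \emph{partial} law has $r=N-m$ and is uniform on the set $\cS$ of $r$-sequences for which $U_r^c$ is tame. Both laws are invariant under reordering the matchings and under relabelling the vertices. Under both, given $U_k$, the first $k$ matchings form a uniform ordered one-factorisation of $U_k$. Let
\[
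\kappa_j=\log L_j-\Ent(M_1,\dots,M_j),\qquad \kappa=\kappa_K .
\]
Thus $\kappa_j$ is the relative entropy of the first $j$ matchings with respect to $\mu_j$. By the variational formula for relative entropy, every function $X$ of the first $K$ matchings satisfies
\begin{equation}\label{eq:dv}
\E X\le\kappa+\log\E_{\mu_K}e^X .
\end{equation}

\begin{lemma}[The planted model]\label{lem:planted}
Under either planted law, the following hold uniformly for $K\le k\le r$.
\begin{enumerate}[label=(\roman*)]
\item $U_k$ is flat with probability $1-n^{-\omega(1)}$.
\item $N^{1-c(H)}|\E I_H(U_k)|=O\bigl((1+\kappa)k^{-2}+n^{-\eta}/k\bigr)$ for every $H\in\cH$.
\item $\kappa\le K^{-9}\kappa_{K_1}+o(1)$.
\end{enumerate}
\end{lemma}

Under $\mu_k$, the graph $U_k$ has density $F(G)|\cG_k|/L_k$ with respect to $G(n,k)$. Denote the second moment of this density by $\chi_k=|\cG_k|L_k^{-2}\sum_{G\in\cG_k}F(G)^2$.

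\begin{lemma}[The last few matchings]\label{lem:second}
There is a constant $k_0\ge3$ such that $\chi_k\le1+O(1/k)$ for $k_0\le k\le K$, and $\chi_k\le n^{O(1)}$ for $1\le k<k_0$.
\end{lemma}

\subsection{Proofs of Theorems~\ref{th:count} and~\ref{th:nest}}

Consider either planted law. For $j\le k\le r$, define
\[
\xi_{j,k}=\sum_{i=j+1}^k\log\pma(U_i)+\log F(U_j)-\log F(U_k).
\]
Given $U_k$, the sequence $M_k,\dots,M_{j+1}$ has planted probability $F(U_j)/F(U_k)$. Its probability in the removal process is $\prod_i\pma(U_i)^{-1}$. Hence $\E e^{-\xi_{j,k}}\le1$ and $\E\xi_{j,k}\ge0$. Since $\xi$ is additive, $\E\xi_{j,k}$ increases with the interval $(j,k]$. Since $x+e^{-x}-1$ is nonnegative and vanishes only at zero,
\begin{equation}\label{eq:xiprob}
\E\xi_{j,k}=o(1)\quad\Longrightarrow\quad \xi_{j,k}\to0\text{ in probability.}
\end{equation}

Lemmas~\ref{lem:expand}(ii) and~\ref{lem:planted} give $\E\log\pma(U_k)=a_k+O((1+\kappa)k^{-2}+n^{-\eta}/k)$ for $K\le k\le r$. The event that $U_k$ is not flat is negligible here, because $\log\pma(U_k)$ and $I_H(U_k)$ are polynomially bounded. Applying~\eqref{eq:dv} to $\log F(U_K)$, and using Lemma~\ref{lem:second} and~\eqref{eq:L}, gives
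\[
\E\log F(U_K)\le\kappa+\log(\chi_KL_K/|\cG_K|)=f(K)+\kappa+o(1).
\]
Adding these estimates yields the inequality on which both bounds rest:
\begin{equation}\label{eq:chain}
\E\log F(U_k)+\E\xi_{K,k}\le f(k)+2\kappa+o(1)\qquad(K\le k\le r).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:count}]
For the lower bound we use the partial law, so $r=N-m$. Let $\cS_0\subseteq\cS$ consist of the sequences for which $U_j^c$ is tame for every $j\le r$. View the first $r$ matchings deleted by the removal process from $K_n$ as an $r$-sequence. By Lemma~\ref{lem:dense} it lies in $\cS_0$ whp. By Lemma~\ref{lem:expand}(ii), each member of $\cS_0$ has probability $e^{f(m)-f(N)+o(1)}$. Therefore
\begin{equation}\label{eq:S0}
|\cS|\ge|\cS_0|=e^{f(N)-f(m)+o(1)}.
\end{equation}

\emph{Step 1: $\kappa=o(1)$.} The chain rule gives
\[
\log|\cS|\le\log L_{K_1}-\kappa_{K_1}+\sum_{j=K_1}^{r-1}\E\log\pma(U_j^c).
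\]
If $U_j$ is flat, then $\|B_{U_j^c}\|\le\sqrt n\,(\log n)/m$ by~\eqref{eq:compl}, so Lemma~\ref{lem:expand} applies to $U_j^c$. By~\eqref{eq:compl} and Lemma~\ref{lem:planted}(ii), we have $N^{1-c(H)}|\E I_H(U_j^c)|=O(n^{0.01}(1+\kappa)/j)$. The sum above is therefore $f(N-K_1)-f(m)+O(n^{0.02}(1+\kappa))$. Comparing with~\eqref{eq:L} and~\eqref{eq:S0} gives $\kappa_{K_1}=O(n^{0.02}(1+\kappa))$. Lemma~\ref{lem:planted}(iii) now gives $\kappa=o(1)$.

\emph{Step 2: most graphs of degree $r$.} By~\eqref{eq:chain} and Theorem~\ref{th:known}(i),
\begin{align*}
\log|\cS|&=\Ent(U_r)+\E\log F(U_r)\\
&\le f(N)-f(m)-\bigl(\log|\cG_r|-\Ent(U_r)\bigr)-\E\xi_{K,r}+o(1).
\end{align*}
In view of~\eqref{eq:S0}, we obtain
\[
|\cS|=(1+o(1))|\cS_0|,\qquad \Ent(U_r)=\log|\cG_r|-o(1),\qquad \E\xi_{K,r}=o(1).
\]
By the first relation, the partial law is within $o(1)$ of the removal process in total variation. By the second and Pinsker's inequality, $U_r$ is within $o(1)$ of uniform. On its support, the law of $U_r$ is $F(G)/|\cS|$. Hence $F(G)=e^{f(r)+o(1)}$ for all but an $o(1)$ fraction of $G\in\cG_r$, and $F(U_r)=e^{f(r)+o(1)}$ whp.

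\emph{Step 3: most graphs of degree $m$.} On $\cS_0$, each $U_i$ with $m<i\le r$ is the complement of a tame graph. Thus~\eqref{eq:compl} and Lemma~\ref{lem:expand}(ii) give $\log\pma(U_i)=a_i+O(n^{-1.1})$. Also $\xi_{m,r}\to0$ in probability by~\eqref{eq:xiprob}. It follows that $F(U_m)=e^{f(m)+o(1)}$ whp under the partial law, and hence whp in the removal process.

In that process, each initial $m$-sequence of a member of $\cS_0$ has probability
\[
e^{f(N-m)-f(N)+o(1)}=e^{-f(m)+o(1)}/|\cG_m|.
\]
For a graph $G$ with $F(G)=e^{f(m)+o(1)}$, the probability of $\cS_0\cap\{U_m=G\}$ is thus at most $(1+o(1))/|\cG_m|$. These probabilities sum to $1-o(1)$, so such graphs make up a $1-o(1)$ fraction of $\cG_m$. Combining this with Step~2,
\[
F(K_n)=\sum_{G\in\cG_m}F(G)F(G^c)\ge(1-o(1))|\cG_m|e^{f(m)+f(r)}=e^{f(N)+o(1)}.
\]

For the upper bound we use the full law, under which $U_j^c$ is distributed as $U_{N-j}$. By~\eqref{eq:L} and~\eqref{eq:chain},
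\[
\log F(K_n)=\log L_{K_1}-\kappa_{K_1}+\E\log F(U_{N-K_1})
\le f(N)-\kappa_{K_1}+2\kappa+o(1).
\]
By Lemma~\ref{lem:planted}(iii), the right side is at most $f(N)-\kappa_{K_1}/2+o(1)$. This proves the theorem.
\end{proof}

Comparing the two bounds, and then using~\eqref{eq:chain} with $k=N$, shows that the full law satisfies
\begin{equation}\label{eq:full}
\kappa=o(1),\qquad \E\xi_{K,N}=o(1).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:nest}]
For $K\le d\le N-K$, \eqref{eq:chain} and~\eqref{eq:full} give
\[
\Ent(U_d)=\log F(K_n)-\E\log F(U_d)-\E\log F(U_{N-d})\ge\log|\cG_d|-o(1),
\]
and Pinsker's inequality applies. For $d<K$, \eqref{eq:full} shows that the first $d$ matchings are within $o(1)$ of $\mu_d$. Under $\mu_d$, the distance from $U_d$ to $G(n,d)$ is at most $\sqrt{\chi_d-1}=o(1)$. The case $d>N-K$ follows by taking complements. Finally, $U_{d_1}\subseteq U_{d_2}$ always, and each of these graphs can be coupled to equal a uniform regular graph whp.
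\end{proof}

\subsection{The full sampler and proof of Theorem~\ref{th:sample}}

Let $m_j(G)$ be the number of $j$-edge matchings of $G$, and let $Z_\lambda(G)=\sum_jm_j(G)\lambda^j$. The \emph{monomer--dimer distribution} gives a matching $M$ probability $\lambda^{|M|}/Z_\lambda(G)$. Jerrum and Sinclair~\cite{JS} showed that, on every graph, one can sample from it within distance $\varepsilon$, and estimate $Z_\lambda(G)$ within a factor $1\pm\varepsilon$ with probability $1-\varepsilon$. Both take time polynomial in $n$, $\lambda$ and $1/\varepsilon$, for $\lambda\ge1$. Let $C$ be a sufficiently large absolute constant, and set $\lambda=n^{C+2}$ and $T=n^{C+1}$.

\begin{algorithm}\label{alg}
On input $G\in\cG_d$, perform $T$ independent trials as follows.
\begin{enumerate}
\item Start with the graph $G$ and weight $W=1$.
\item Repeat $d$ times. Multiply $W$ by $Z_\lambda/\lambda^{n/2}$ of the current graph and draw a matching from its monomer--dimer distribution. If the matching is perfect, delete it. Otherwise end the trial with $W=0$.
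\end{enumerate}
Return the matchings of one trial, chosen with probability proportional to its weight. Report failure if all weights are zero.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{th:sample}]
Running the subroutines with $\varepsilon=n^{-3}/T$ takes polynomial time and changes the output law by $o(1)$. We may therefore treat them as exact. A trial produces an ordered one-factorisation $x$ with probability $1/W(x)$, so $\E W=F(G)$. By Jensen's inequality, applied to the total weight of the other trials, $x$ is returned with probability at least
\[
\frac{T}{W(x)+(T-1)F(G)}\ge\frac1{F(G)}\Bigl(1-\frac{W(x)}{TF(G)}\Bigr).
\]
It suffices to show that $W(x)\le n^CF(G)$ for all but an $o(1)$ fraction of $x$. By Theorem~\ref{th:nest} and Markov's inequality, it is enough to prove this whp when $G=U_d$ and $x=(M_d,\dots,M_1)$ come from the full planted law. By~\eqref{eq:full}, events concerning the first $K$ matchings can be studied under $\mu_K$.

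We first show that whp $\rho(U_k)\le n^C$ for all $k\le d$, where $\rho=m_{n/2-1}/m_{n/2}$. For $k\ge K$ this follows from Lemmas~\ref{lem:planted}(i) and~\ref{lem:expand}(i), and for $k=1$ it is clear.

Let $2\le k\le K$, and let $M'$ be a matching that misses only $u$ and $v$. Suppose $G'\in\cG_k$ contains $M'$ but not $uv$. Choose edges $ux$ and $vy$, and an edge $x'y'\notin M'$ at distance at least two from $\{u,v,x,y\}$. Replace these three edges by $uv,xx',yy'$. Each resulting graph arises in at most $(nk)^2$ ways. Summing over $M'$ gives $\E m_{n/2-1}\le n^4\,\E\pma$ in $G(n,k)$.

Now take a uniform pair consisting of a graph in $\cG_{k-1}$ and a perfect matching disjoint from it. Their union is $G(n,k)$ biased by $\pma$, so it satisfies $\E\rho\le n^4$. By Lemma~\ref{lem:pack}, the density of $(U_{k-1},M_k)$ under $\mu_k$ with respect to this pair has second moment $(1+o(1))\chi_{k-1}$. Cauchy--Schwarz bounds the probability of $\rho(U_k)>n^C$ by $(2\chi_{k-1}n^{4-C})^{1/2}\le1/n$. A union bound proves the claim.

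The numbers $m_j$ are log-concave~\cite{HL}, so $\rho\le n^C$ implies $Z_\lambda/\lambda^{n/2}=(1+O(n^{-2}))\pma$. With $j=\min\{d,K\}$, we conclude that whp
\[
\frac{W}{F(U_d)}=(1+o(1))\,e^{\xi_{j,d}}\,\frac{\prod_{k\le j}\pma(U_k)}{F(U_j)} .
\]
Here $\xi_{j,d}\to0$ in probability by~\eqref{eq:xiprob} and~\eqref{eq:full}. Under $\mu_j$ we have $F(U_j)\ge L_j/(n|\cG_j|)=e^{f(j)+o(1)}/n$ with probability at least $1-1/n$.

It remains to bound the numerator. Write $\bar p_k=\E\pma(G(n,k))$. Theorem~\ref{th:known}(ii) gives $\prod_{3\le k\le j}\bar p_k=e^{f(j)+O(1)}$. For $k_0\le k\le j$, Cauchy--Schwarz gives
\[
\E_{\mu_k}\bigl|\pma(U_k)/\bar p_k-1\bigr|=O(k^{-3/2}+n^{-1/6}).
\]
These bounds have sum $O(1)$, so whp $\prod_{k_0\le k\le j}\pma(U_k)/\bar p_k\le n$. For $3\le k<k_0$, Cauchy--Schwarz gives $\E_{\mu_k}(\pma(U_k)/\bar p_k)=O(\chi_k^{1/2})=n^{O(1)}$. Finally, $\pma(U_1)=1$ and $\E_{\mu_2}\pma(U_2)=\chi_2L_2/|\cG_2|=n^{O(1)}$. Markov's inequality now gives $W/F(U_d)\le n^{O(1)}$ whp, with an exponent that does not depend on $C$. This completes the proof.
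\end{proof}

\section{Local repairs and proof of Lemma~\ref{lem:expand}}\label{sec:repair}

Write $B=B_G$ and $\delta=1/1000$. Entries of $B$ are bounded by $\|B\|$, so $k\ge n^\delta/2$. For $t\in[0,1]$, let $D=(J-I)/N+tB$. This matrix is symmetric and stochastic, has zero diagonal and entries at most $1/k$, and satisfies $\|D-J/n\|\le2n^{-\delta}$. Give a matching the weight $\prod_eD(e)$. Let $Z(S)$ be the total weight of the perfect matchings of $[n]\setminus S$. All sets $S$ and $T$ below have bounded size.

\subsection{The repair}

Fix a constant $\ell$ such that $(2n^{-\delta})^{\ell/3}\le n^{-6}$. Let $|T|$ be odd. For $u\notin T$ put $h(u)=Z(T+u)$, and let $\bar h=\frac1n\sum_{u\notin T}h(u)$.

Given a perfect matching $M$ of $[n]\setminus(T+u)$, let $\Pi$ be the involution that swaps matched vertices and fixes $T+u$. Put $P=D\Pi$. This matrix is doubly stochastic, and for every $M$ its powers satisfy
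\begin{equation}\label{eq:mix}
P^j(x,y)\le1/k\quad(j\ge1),\qquad P^j(x,y)=1/n+O(n^{-6})\quad(j\ge\ell/3).
\end{equation}
A walk $u=u_0,u_1,\dots,u_\ell$ has weight $\prod_iP(u_{i-1},u_i)=\prod_iD(u_{i-1},v_i)$, where $v_i=\Pi u_i$. Call it \emph{simple} if it avoids $T$ and $u_i\notin\{u_j,\Pi u_j\}$ for all $j<i$.

Along a simple walk, replace the edges $v_iu_i$ of $M$ by the edges $u_{i-1}v_i$. The new matching misses $T+u_\ell$, and the reversed walk is simple for it. This operation is an involution on pairs consisting of a matching and a simple walk. It preserves the product of their weights. Hence the pairs whose walk starts at $u$ have the same total weight as those whose walk ends at $u$. Adding the non-simple walks to both sides and using~\eqref{eq:mix}, we get
\begin{equation}\label{eq:balance}
h(u)-\Out(u)=(1+O(n^{-5}))\bar h-\In(u).
\end{equation}
Here $\Out(u)$ and $\In(u)$ are the total weights of the pairs whose walk is non-simple and, respectively, starts or ends at $u$.

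At each step a walk has $O(1)$ forbidden targets, so $\Out(u)=O(h(u)/k)$. To bound $\In(u)$, fix a starting vertex $u'\ne u$ and a matching that misses $T+u'$. The walks from $u'$ to $u$ that visit a given $s\in T$ at time $i$ have weight $P^i(u',s)P^{\ell-i}(s,u)=O(1/(kn))$. Those with a coincidence at times $j<i$ contribute sums of the form
\[
\sum_xP^j(u',x)\,P^{i-j}(x,\tilde x)\,P^{\ell-i}(\tilde x,u),\qquad \tilde x=x\ \text{ or }\ \tilde x=\Pi x .
\]
The case $(j,i)=(0,\ell)$ is impossible, since $\Pi u'=u'\ne u$. Thus one exponent is at least $\ell/3$ and another is positive. Bound these two factors by $2/n$ and $1/k$, and sum the third over $x$. The result is again $O(1/(kn))$. Including $u'=u$, we obtain $\In(u)=O(\bar h/k+h(u)/n)$.

It follows from~\eqref{eq:balance} that $h(u)=(1+O(1/k))\bar h$. For $|S|$ even, $a\notin S$ and $T=S+a$, we also have
\begin{equation}\label{eq:row}
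Z(S)=\sum_{u\notin T}D(a,u)h(u).
\end{equation}
Therefore $Z(S+a+a')=(1+O(1/k))Z(S)$ for every $a'\notin T$.

For $t<1$ we have $Z(\varnothing)>0$. Put $z(S)=Z(S)/Z(\varnothing)$, so that $z(S)=1+O(1/k)$. Then
\begin{equation}\label{eq:deriv}
\frac{d}{dt}\log Z(\varnothing)=\frac12\sum_{u\ne v}B(u,v)\,z(\{u,v\})=O(n).
\end{equation}
Hence $Z(\varnothing)>0$ also at $t=1$, where $Z(S)=k^{-(n-|S|)/2}\pma(G-S)$. This proves part~(i).

\subsection{Iterating the repair}

A \emph{diagram} is a loopless multigraph with distinguished roots, in which every component contains a root. Given distinct labels in $[n]$ for the roots, its value is $\sum_\phi\prod_eD(\phi(e))$, summed over injective extensions $\phi$ of the labelling. A \emph{weighted} diagram has in addition an even vertex set $V'$, and carries the factor $z(\phi(V'))$ inside the sum. The \emph{excess} is the number of edges minus the number of non-root vertices. Summing along a spanning forest with one root in each tree shows that a diagram of excess $j$, weighted or not, has value $O(k^{-j})$.

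Classify the non-simple walks by the equalities among $u_0,v_1,u_1,\dots,v_\ell,u_\ell$ and the vertices of $T$. For each pattern, sum over the matchings that contain the pairs $v_iu_i$ with $v_i\neq u_i$. This writes $\Out(u)/Z(\varnothing)$ and $\In(u)/Z(\varnothing)$ as finite sums of weighted diagrams with roots $T+u$. Their edges are the $\ell$ steps $u_{i-1}v_i$ and the distinct matched pairs; patterns with loops have value zero. Each diagram has excess at least one, because a non-simple walk either closes a cycle or joins $u$ to another root.

Let $Q(u)=\Out(u)-\In(u)$ and $T=S+a$. Equations~\eqref{eq:balance} and~\eqref{eq:row} give
\[
Z(S+a+a')-Z(S)=\sum_{u\in T}D(a,u)h(a')+\sum_{u\notin T}D(a,u)\bigl(Q(a')-Q(u)\bigr)+O(n^{-5}Z(\varnothing)).
\]
Divide by $Z(\varnothing)$ and telescope. For every even $S$, we find that $z(S)-1$ is a signed sum of weighted diagrams with roots $S$ and excess at least one, up to an error $O(n^{-5})$. The list of diagrams depends only on $|S|$.

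Substitute this formula for the factor $z(\phi(V'))$ in each weighted diagram. Split the resulting sums according to which new vertices coincide with old ones. Excesses add under substitution, and identifying vertices can only increase them. After $\lceil5/\delta\rceil$ rounds, the diagrams that are still weighted are $O(n^{-5})$. Thus, up to $O(n^{-5})$, the quantity $z(\{u,v\})$ is a fixed signed sum of unweighted diagrams with roots $u,v$.

Insert this into~\eqref{eq:deriv}. Together with the edge $uv$, each diagram is connected. Expand each factor $D(e)=1/N+tB(e)$ and integrate over $t$. Deleting $j$ edges from a connected graph leaves at most $j+1$ components. With $x=1/k$ and $y=1/N$, we therefore obtain a finite sum of terms
\[
(\text{polynomial in }x,y)\cdot N^{1-c(H)}I_H(G),
\]
where $H$ is a loopless multigraph. Each of the following reductions preserves this form and decreases $|V(H)|+|E(H)|$.
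\begin{itemize}
\item Parallel edges are reduced using $B(e)^2=(x-2y)B(e)+y(x-y)$.
\item Summing out an isolated vertex gives the factor $N(1+(2-|V(H)|)y)$.
\item The rows of $B$ sum to zero. So the sum over the unused labels of a leaf is minus the sum over the labels of the other vertices, which identifies the leaf with another vertex.
\end{itemize}
We are left with the graph with no vertices and with simple graphs of minimum degree at least two. Hence there is a fixed polynomial $R$ such that
\begin{equation}\label{eq:raw}
\log\pma(G)=\log N!!+\frac n2\log\frac kN+NR(x,y)+\sum_{H\in\cH}p_H(x,y)N^{1-c(H)}I_H(G)+O(n^{-4}).
\end{equation}

\subsection{The main term}

We identify $R$ by evaluating~\eqref{eq:raw} on three graphs. First take $G\sim G(n,k)$ with $k=\lceil n^{1/400}\rceil$. By Theorem~\ref{th:known}(iii), whp $\|B_G\|\le n^{-\delta}$. Also $\E|I_H(G)|=O(1)$, since $|B_G|\le G/k+1/N$ entrywise and $|V(H)|\le|E(H)|$. By Theorem~\ref{th:known}(ii), whp $\log\pma(G)=a_k+O(1)$. Comparing~\eqref{eq:ak} and~\eqref{eq:raw} gives
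\[
R(x,0)-g(x)/2=O((\log n)/n)=O(x^{399})
\]
along a sequence $x\to0$. The left side is analytic, so this bound holds for all small $x$. Consequently
\[
NR(x,y)=\tfrac n2g(x)+\Phi(x,y)+O(nx^{399}),
\]
where $\Phi(x,y)=\alpha_0+\alpha_1x+\alpha_2y+\cdots$ is a fixed function analytic near the origin. For $k\ge K$ the last error is $O(n^{-2})$, and for $k\ge N-1$ it is $O(n^{-4})$.

Next take $G=K_n$. Then $B=0$, so $\Phi(y,y)=-\frac n2g(y)+O(n^{-4})=-\frac14-\frac y3+O(y^2)$. Thus $\alpha_0=-1/4$ and $\alpha_1+\alpha_2=-1/3$.

Finally take $G=K_n-M$ for a perfect matching $M$. The edges of $H$ that an injection maps into $M$ are disjoint, so $I_H(M)=O(n^{|V(H)|-|E(H)|})=O(1)$. By~\eqref{eq:compl}, $I_H(G)=O(n^{-3})$. Inclusion--exclusion gives
\[
\frac{\pma(G)}{N!!}=\sum_{j=0}^{n/2}\frac{(-1/2)^j}{j!}\prod_{i=0}^{j-1}\Bigl(1+\frac1{N-2i}\Bigr)
=e^{-1/2}\Bigl(1-\frac y2+\frac{3y^2}8+O(y^3)\Bigr),
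\]
whose logarithm is $-\frac12-\frac y2+\frac{y^2}4+O(y^3)$. Here $x=y/(1-y)$. Subtracting the identity for $K_n$ from~\eqref{eq:raw}, the same logarithm equals
\[
\tfrac n2\bigl(\log(1-y)+g(x)-g(y)\bigr)+\Phi(x,y)-\Phi(y,y)+O(y^3)
=-\tfrac12-\tfrac y2+\bigl(\tfrac14+\alpha_1\bigr)y^2+O(y^3).
\]
Hence $\alpha_1=0$ and $\alpha_2=-1/3$. Since $y\le x$, we have $\Phi(x,y)=-\frac14-\frac y3+O(x^2)$. Part~(ii) follows from~\eqref{eq:ak} and~\eqref{eq:raw}.\qed

\section{Proof of Lemma~\ref{lem:dense}}\label{sec:dense}

Stop the process at degree $m$ or at the first graph that is not flat. Consider a step from a flat $G\in\cG_k$ with $k>m$. Write $B=B_G$ and $D=G/k$, let $M$ be the deleted matching, and put $\Delta=M-D$. Then
\begin{equation}\label{eq:step}
B_{G-M}=B-\Delta/(k-1).
\end{equation}
Expectations below are conditional on the past. By Lemma~\ref{lem:expand}(i), any $t$ disjoint edges of $G$ lie in $M$ with probability $(1+O(1/k))k^{-t}$. Two edges that share a vertex never both lie in $M$. So, for distinct pairs $e,e'$ and a bounded set $S$ of pairs,
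\begin{equation}\label{eq:moments}
\begin{gathered}
\E\Delta(e)=O(D(e)/k),\qquad \E\prod_{e\in S}|\Delta(e)|=O(k^{-|S|}),\\
\E\,\Delta(e)\Delta(e')=-\one\{e\cap e'\ne\varnothing\}D(e)D(e')+O(k^{-3}).
\end{gathered}
\end{equation}

\paragraph{Flatness.}
We use the matrix Azuma inequality~\cite{Tro}: a martingale of symmetric $n\times n$ matrices with increments of norm at most $b_i$ moves by more than $u$ in norm with probability at most $2n\exp(-u^2/(8\sum_ib_i^2))$. In~\eqref{eq:step} the drift has norm $O(k^{-2})$ and the centred increment has norm at most $2/(k-1)$. At degree $k$, the accumulated drift is therefore $O(1/k)$. The martingale part is at most $(\log n)/(2\sqrt k)$ with probability $1-n^{-\omega(1)}$. Since $B_{K_n}=0$, whp the process stays flat down to degree $m$.

\paragraph{A bilinear estimate.}
Fix $H=(V,E)\in\cH$ and distinct edges $e,e'\in E$. Assign an arbitrary matrix $X$ to $e$, the matrix $B$ to $e'$, and matrices with entries $O(1/k)$ to the other edges. We claim that the sum of the product of these entries, over injections $V\to[n]$, is
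\begin{equation}\label{eq:bilinear}
O\bigl(\|B\|\,\|X\|_F\,n^{|V|-2}k^{2-|E|}\bigr)=O(n^{-0.48}\|X\|_F).
\end{equation}
To see this, fix the labels of all vertices except the endpoints of $e'$. Since $H$ is simple and $B$ has zero diagonal, the remaining sum has the form $\alpha^{\mathsf T}B\beta$, and is at most $\|B\|\|\alpha\|_2\|\beta\|_2$. If $e$ is disjoint from $e'$, finish with $\sum_{u,v}|X(u,v)|\le n\|X\|_F$. Otherwise use $\sum_v\|X(\cdot,v)\|_2\le\sqrt n\|X\|_F$, or its analogue for rows. The last equality in~\eqref{eq:bilinear} uses $|V|\le|E|\le b$ and $\|B\|\le n^{-0.49}$.

\paragraph{The subgraph counts.}
By~\eqref{eq:step}, $I_H(G-M)-I_H(G)=\sum_{\varnothing\ne S\subseteq E}\Gamma_S$, where
\[
\Gamma_S=\Bigl(\frac{-1}{k-1}\Bigr)^{|S|}\sum_\phi\prod_{e\in S}\Delta(\phi(e))\prod_{e\notin S}B(\phi(e)).
\]
For $|S|=1$, apply~\eqref{eq:bilinear} with $X=\E\Delta$, whose Frobenius norm is $O(\sqrt n\,k^{-3/2})$. For $|S|=2$, apply it to the main term in~\eqref{eq:moments} with $X=D$, whose Frobenius norm is $\sqrt{n/k}$. The error term for $|S|=2$, and all terms with $|S|\ge3$, have expectation $O(k^{-3}n^{|V|}k^{-|E|})$. In every case $\E\Gamma_S=O(n^{-2.4})$.

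For $|S|\ge2$, sum along two edges of $S$, using that $|\Delta|$ has row sums at most two. This gives the deterministic bound $|\Gamma_S|=O(n^{|V|-2}k^{-|E|})=O(n^{-1.99})$.

For $|S|=1$, we can write $\Gamma_S=\langle\Delta,\Xi\rangle/(k-1)$, where $\Xi$ depends only on $G$. By~\eqref{eq:bilinear} and duality, $\|\Xi\|_F=O(n^{-0.48})$. By~\eqref{eq:moments}, the covariance matrix of $(M(e))_{e\in G}$ has absolute row sums $O(n/k^2)$. Hence $\Var\Gamma_S=O(nk^{-4}n^{-0.96})=O(n^{-3.9})$.

Starting from $I_H(K_n)=0$, the total drift is $O(n^{-1.4})$ and the martingale part has variance $O(n^{-2.9})$. By Doob's inequality, whp $|I_H|\le n^{-1.2}$ throughout. A union bound over $\cH$ finishes the proof.\qed

\section{The planted model: proof of Lemma~\ref{lem:planted}}\label{sec:planted}

Condition on the unordered set $\{P_1,\dots,P_r\}$ of matchings, whose order is then uniform. Write $\bar P=U_r/r$ and $B_*=B_{U_r}$. Under the full law, $B_*=0$. Under the partial law, \eqref{eq:compl} and tameness give
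\[
\|B_*\|\le\sqrt m\,(\log n)/r,\qquad |I_H(U_r)|\le n^{-1.2}.
\]
In both cases $|B_*|$ has entries at most $1/N$ and row sums at most $2m/N$, and $\bar P$ has entries at most $2/N$.

\paragraph{Part (i).}
Reveal $M_r,M_{r-1},\dots$ in turn. The conditional mean of $M_k$ is exactly $U_k/k$. By~\eqref{eq:step}, the matrices $B_{U_k}$ form a martingale started at $B_*$, with increments of norm at most $2/(k-1)$. The matrix Azuma inequality gives~(i).

\paragraph{Part (ii).}
Let $H=(V,E)$ and $X_i=P_i-\bar P$. Then $B_{U_k}$ is $B_*$ plus the average of $k$ of the matrices $X_i$, sampled without replacement.

Expand $I_H(U_k)$. Let $E_0$ be the set of edges that take the factor $B_*$, and partition $E\setminus E_0$ according to the sampled index. A partition with $j$ classes has coefficient $O(k^{j-|E\setminus E_0|}r^{-j})$, multiplying a sum over distinct indices. Remove the distinctness condition by inclusion--exclusion, which merges classes. Since $k\le r$, the conditional expectation of $I_H(U_k)$ is a finite sum of terms $O(k^{-s})\,\Lambda(E_0,\mathcal P)$. Here $\mathcal P$ is a partition of $E\setminus E_0$, $s=\sum_{A\in\mathcal P}(|A|-1)$, and
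\[
\Lambda(E_0,\mathcal P)=\sum_\phi\prod_{e\in E_0}B_*(\phi(e))\prod_{A\in\mathcal P}\Bigl(\frac1r\sum_{i=1}^r\prod_{e\in A}X_i(\phi(e))\Bigr).
\]
Because $\sum_iX_i=0$, this vanishes if $\mathcal P$ has a singleton class. For $s=0$ the only remaining term is $I_H(U_r)=O(n^{-1.2})$.

Suppose $s=1$, so that $\mathcal P$ is a single class $\{e,e'\}$. Its factor is the average of $P_i(\phi(e))P_i(\phi(e'))$, minus $\bar P(\phi(e))\bar P(\phi(e'))$. We bound each part by choosing a spanning forest of $H$, summing along its edges, and bounding the other edges by their largest entries.
\begin{itemize}
\item The first part vanishes unless $e$ and $e'$ are disjoint. In that case take a spanning forest containing both. It also contains an edge of $E_0$, since every component of $H$ has at least three vertices.
\item For the second part, take any spanning forest containing an edge of $E_0$.
\end{itemize}
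In each case the forest edge in $E_0$ contributes $2m/N$. Each component contributes a factor $n$ and has a non-forest edge with entries $O(1/N)$. Thus $\Lambda=O(m/N)=O(n^{-\eta})$.

Suppose $s\ge2$. Use $|X_i|\le P_i+2/N$ and $|B_*|\le1/N$. Then $|\Lambda|$ is at most a bounded sum of terms of the following kind: $N^{-|E\setminus E(H')|}$ times the average number of embeddings of a spanning subgraph $H'\subseteq H$ into a union of at most $b$ randomly chosen matchings.

Let $Y$ be the number of cycles of length at most $b$ in $U_b$. Each component of $H'$ has $O(n)$ embeddings. By exchangeability, a component containing a cycle has $O(\E Y)$ embeddings in expectation. If $H'$ is a forest, it omits at least $c(H')$ edges, since $|E|\ge|V|$. Otherwise it omits at least $c(H')-c(H)$ edges, and we use the bound $O(\E Y)$ for one component. In both cases $N^{1-c(H)}\E|\Lambda|=O(1+\E Y)$.

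It remains to show that $\E Y=O(1+\kappa)$. By~\eqref{eq:dv}, it suffices to prove $\E_{\mu_K}e^Y=O(1)$. Under $\mu_K$, the first $b$ matchings have bounded density with respect to independent uniform matchings. A uniform matching contains $t$ given edges with probability at most $(O(1)/n)^t$. Hence there are $j$ vertex-disjoint cycles of length at most $b$ with probability at most $O(1)^j/j!$. As degrees are bounded, $Y$ is at most a constant times the largest such $j$. This gives $\E_{\mu_K}e^Y=O(1)$ and proves~(ii).

\paragraph{Part (iii).}
Split the first $K_1$ matchings into $K^9$ consecutive blocks of length $K$. Each block has entropy $\log L_K-\kappa$. By invariance under relabelling, this entropy equals the entropy of the block's orbit under $S_n$ plus the expected logarithm of the size of that orbit.

Given the first $i$ blocks, the next one must avoid the $iK$-regular graph $U_{iK}$. By Lemma~\ref{lem:pack}, a fraction $\exp(-iK^2/2+O(K_1^4/n))$ of every orbit does so, whatever the earlier blocks are. The conditional entropy of the next block is therefore at most $\log L_K-\kappa-iK^2/2+O(K_1^4/n)$. Summing over $0\le i<K^9$ and using~\eqref{eq:L} gives
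\[
\Ent(M_1,\dots,M_{K_1})\le\log L_{K_1}-K^9\kappa+O(K_1^5/n).
\]
Since $K_1^5/n=o(1)$, this proves~(iii).\qed

\section{Proof of Lemma~\ref{lem:second}}\label{sec:second}

We use an inequality of Bristiel and Caputo~\cite{BC}, whose case $p=2$ is due to Carlen, Lieb and Loss~\cite{CLL}. For $p\ge1$ and a nonnegative $k\times k$ matrix $X$ with rows $X_i$,
\begin{equation}\label{eq:BC}
\per X\le\max\{1,k!/k^{k/p}\}\prod_i\|X_i\|_p .
\end{equation}
Put $W_0=(k!)^n(n/(ek))^{nk/2}$. By~\eqref{eq:L} and Theorem~\ref{th:known}(i),
\begin{equation}\label{eq:target}
L_k^2/|\cG_k|=2^{k-1/2}W_0\exp\bigl(-k^2/4+k/2-1/4+O(k^5/n)\bigr).
\end{equation}

\paragraph{A Gaussian representation.}
Two ordered one-factorisations $(M_i)$ and $(M'_j)$ of the same graph define a permutation $\sigma_v\in S_k$ at each vertex $v$. Namely, $\sigma_v(i)=j$ if the edge of $M_i$ at $v$ belongs to $M'_j$. Then $M_i\cap M'_j$ is a perfect matching of $V_{ij}=\{v:\sigma_v(i)=j\}$. Conversely, any $\sigma\in S_k^n$ and any perfect matchings of the sets $V_{ij}$ give such a pair, provided that no edge is repeated. Hence
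\[
\sum_GF(G)^2=\sum_\sigma w(\sigma)\,q(\sigma).
\]
Here $w(\sigma)$ counts the choices of matchings, and $q(\sigma)$ is the probability that a uniform choice repeats no edge.

Let $X$ be a $k\times k$ matrix of independent standard Gaussians. The number of perfect matchings of an $s$-set is $\E X_{11}^s$. So $w(\sigma)=\E\prod_{v,i}X_{i,\sigma_v(i)}$ and
\[
\sum_\sigma w(\sigma)=\E(\per X)^n.
\]
For fixed $k$, \eqref{eq:BC} with $p=2$ bounds this by $(k!)^nk^{-nk/2}(\E\|X_1\|_2^n)^k=n^{O(1)}W_0$. With~\eqref{eq:target}, this proves the second assertion. From now on $k_0\le k\le K$, with $k_0$ large. Call a contribution \emph{negligible} if it is $O(W_0e^{-k^3})$.

\paragraph{Evaluating the integral.}
Let $\tau=\sqrt{n/k}$, and write $|X|$ for the entrywise absolute value. Apply~\eqref{eq:BC} with $p=3/2$, for which $k!\ge k^{k/p}$. Then use $\log u\le u-1$ and the inequality $\frac23(u^{3/2}-1)-\frac12(u^2-1)\le-\frac16(u-1)^2$, valid for $u\ge0$. This gives
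\begin{equation}\label{eq:envelope}
(\per|X|)^ne^{-\|X\|_F^2/2}\le W_0\exp\Bigl(-\frac16\sum_{i,j}(|X_{ij}|-\tau)^2\Bigr).
\end{equation}
The right side has integral $W_0e^{O(k^2)}$. Its integral is negligible outside the region $\mathcal R$ where $\bigl||X_{ij}|-\tau\bigr|\le k^2$ for all $i,j$.

On $\mathcal R$, all terms of the permanent have absolute value $(1+o(1))\tau^k$. If the sign matrix of $X$ does not have rank one, then some $2\times2$ submatrix has negative product of entries. The terms using that submatrix nearly cancel in pairs, so $|\per X|\le(1-k^{-2})\per|X|$. These sign patterns are therefore negligible.

The $2^{2k-1}$ rank-one patterns contribute equally, because $n$ is even. For the positive pattern, write $X_{ij}=\tau+\zeta_{ij}$. Let $\zeta^\circ$ be the projection of $\zeta$ onto the $(k-1)^2$-dimensional space of matrices with zero row and column sums. For a uniform $\pi\in S_k$, the sum $\sum_i\zeta_{i,\pi(i)}$ has mean $\frac1k\sum_{i,j}\zeta_{ij}$ and variance $\|\zeta^\circ\|_F^2/(k-1)$. A second-order expansion of $\log\per X$ on $\mathcal R$ gives
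\[
(\per X)^ne^{-\|X\|_F^2/2}
=W_0\exp\Bigl(-\|\zeta\|_F^2+\frac{k\,\|\zeta^\circ\|_F^2}{2(k-1)}+O(k^{11}n^{-1/2})\Bigr).
\]
Integrating against $(2\pi)^{-k^2/2}d\zeta$ and summing over the patterns,
\begin{equation}\label{eq:W}
\sum_\sigma w(\sigma)\le2^{k-1/2}W_0\Bigl(\frac{k-1}{k-2}\Bigr)^{(k-1)^2/2}e^{O(1/k)}
=2^{k-1/2}W_0\,e^{k/2-1/4+O(1/k)}.
\end{equation}

\paragraph{Repeated edges.}
Call $\sigma$ \emph{typical} if, for all $i\ne i'$ and $j\ne j'$,
\[
|V_{ij}|=(1\pm k^{-4})\frac nk,\qquad |V_{ij}\cap V_{i'j'}|=(1\pm k^{-4})\frac n{k(k-1)}.
\]
The total weight of the atypical $\sigma$ is at most $\E[(\per|X|)^n\,\Prb_X(\sigma\text{ is atypical})]$. Here, under $\Prb_X$, the $\sigma_v$ are independent with probabilities proportional to $\prod_i|X_{i,\sigma_v(i)}|$. On $\mathcal R$, these probabilities are within a factor $1+o(k^{-4})$ of uniform. By Hoeffding's inequality, $\sigma$ is then atypical with probability $e^{-\Omega(nk^{-12})}$. By~\eqref{eq:envelope}, the atypical $\sigma$ are negligible.

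Fix a typical $\sigma$ with $w(\sigma)>0$, and choose the $k^2$ matchings in turn. The sets $V_{ij}$ and $V_{i'j'}$ can meet only if $i\ne i'$ and $j\ne j'$, which gives $k^2(k-1)^2/2$ unordered pairs. For such a pair, the number of edges of the earlier matching that lie inside the later set has mean $(1+O(k^{-4}))\,n/(2k(k-1)^2)$. By Azuma's inequality, all these numbers are within a factor $1\pm k^{-4}$ of their means, except with probability $e^{-\Omega(nk^{-13})}$.

Suppose the earlier matchings are disjoint and obey these bounds. By Lemma~\ref{lem:pack}, the matching on $V_{ij}$ avoids the $t$ earlier edges inside $V_{ij}$ with probability $\exp(-t/|V_{ij}|+O(k^5/n))$. Multiplying these conditional probabilities gives
\[
q(\sigma)\le\exp\Bigl(-\frac{k^2(k-1)^2}2\cdot\frac{1+O(k^{-4})}{2(k-1)^2}+O(k^7/n)\Bigr)+e^{-\Omega(nk^{-13})}
=e^{-k^2/4+O(1/k)}.
\]
Together with~\eqref{eq:W} and~\eqref{eq:target}, this gives $\chi_k\le1+O(1/k)$.\qed

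\section{Extensions and limitations}

The sampler has error $o(1)$, and we have not optimised its exponent. The argument does not give an arbitrarily small prescribed error in polynomial time.

Theorem~\ref{th:nest} does not cover odd $n$, bounded $d_1$, or bounded $n-d_2$. For odd $n$, the natural step is to remove a $2$-factor. This would require analogues of Lemmas~\ref{lem:expand} and~\ref{lem:second}, which we have not proved. At bounded degree, a union of matchings differs from the uniform regular graph in its short cycle counts, so a different coupling is needed.

\appendix
\section{Proof of Lemma~\ref{lem:pack}}\label{sec:packing}

Order the edges of $G_1$ and let $xy$ be one of them. Let $\cA$ be the set of permutations that map all earlier edges to non-edges of $G_2$. Let $\cA'\subseteq\cA$ consist of those that map $xy$ to an edge of $G_2$.

For $\pi\in\cA$, call a vertex \emph{blocked} if it is within distance two of $\pi(x)$ or $\pi(y)$ in $G_2\cup\pi(G_1)$. There are $O(\Delta^2)$ blocked vertices. Given distinct unblocked $w,w'$, exchange the values $\pi(x)$ and $w$, and the values $\pi(y)$ and $w'$. The new permutation lies in $\cA$, unless $ww'$ is the image of an earlier edge and $\pi(x)\pi(y)\in G_2$. The triple $(\pi,w,w')$ can be recovered from the new permutation and the pair $(\pi(x),\pi(y))$.

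First take $\pi\in\cA$ and let $(w,w')$ be an oriented edge of $G_2$. It is not the image of an earlier edge, so the new permutation lies in $\cA'$. Hence
\[
|\cA|\bigl(2|E(G_2)|-O(\Delta^3)\bigr)\le|\cA'|\,s^2 .
\]
Next take $\pi\in\cA'$ and $ww'\notin\pi(G_1)$. The new permutation lies in $\cA$, and $\pi(x)\pi(y)$ is an edge of $G_2$. Hence
\[
|\cA'|\bigl(s^2-O(\Delta^2s)\bigr)\le2|E(G_2)|\,|\cA| .
\]
Therefore $|\cA'|/|\cA|=2|E(G_2)|/s^2+O(\Delta^3/s^2)$. Multiplying the factors $1-|\cA'|/|\cA|$ over the at most $s\Delta/2$ edges of $G_1$ proves the lemma.\qed

\end{document}
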